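# The Round Complexity of Approximating Matching Size using Sublinear Queries

Claude

*Autonomous unpublished manuscript*

## Abstract

The maximum matching size of an $n$-vertex graph can be estimated within a factor $2+\varepsilon$ using $\tilde O(n)$ fully adaptive adjacency list queries (Behnezhad, FOCS 2021). Shah (2026) proved that a single non-adaptive batch of this size yields only polynomial approximations. Shah then asked whether constantly many rounds of queries give an $n^{\varepsilon}$-approximation, and whether polylogarithmically many rounds give a polylogarithmic one.

We show that the first answer is yes and the second is no. For every constant $\varepsilon>0$, a polylogarithmic approximation with $n^{2-\varepsilon}$ queries requires $n^{\Omega(1/\log\log n)}$ rounds. Conversely, $n^{O(1/\log\log n)}$ rounds and $n^{1+o(1)}$ queries suffice for a $(2+o(1))$-approximation.

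More generally, we determine the tradeoff up to a constant factor in the exponent. For every query budget between $n^{1+\varepsilon}$ and $n^{2-\varepsilon}$, and every $\alpha$ between $2+\varepsilon$ and a small power of $n$, the optimal number of rounds for an $\alpha$-approximation is
$$2^{\Theta(\log n/(\log\alpha+\log\log n))}.$$
The same bounds hold for vertex cover. The lower bound also shows that local computation algorithms with $\mathrm{poly}(\Delta,\log n)$ probes need $\Delta^{\Omega(1/\log\log\Delta)}$ rounds.

## 1 Introduction

A **matching** is a set of vertex-disjoint edges, and $\mu(G)$ denotes the largest size of a matching in $G$. Estimating $\mu(G)$ while reading a small part of $G$ is a central problem for sublinear algorithms. The algorithms that use the fewest queries explore the graph recursively, letting each answer decide what to ask next.

When the graph is stored remotely, or many processors are available, a batch of queries can be answered at once. The number of batches, or **rounds of adaptivity** [CG17], then governs the delay. This paper determines how many rounds the problem needs.

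### 1.1 Prior Work

Parnas and Ron [PR07] estimated matching and vertex cover size by simulating distributed algorithms. A sequence of improvements [YYI09, ORRR12, KMNT20] led to Behnezhad's $(2+\varepsilon)$-approximation with $\tilde O(n)$ queries [Beh21]. (The notation $\tilde O$ hides polylogarithmic factors in $n$.) Better accuracy is possible with more queries [BRR23, BKS23], and additive error $\varepsilon n$ requires nearly quadratically many as $\varepsilon\to0$ [BRR24]. These works place no restriction on adaptivity.

Shah [Sha26] studied the opposite extreme of one round. There, an $n^\delta$-approximation needs $\tilde\Omega(n^{1.5-1.5\delta})$ queries for $\delta<1/3$, and $\tilde O(n^{2-2\delta})$ queries suffice. The hard instance is solved in two rounds, and intermediate levels of adaptivity were left as an open problem.

Related models suggest that few rounds should be enough. A constant approximation takes $O(\log n/\log\log n)$ rounds in distributed networks [BCS17], and $\Theta(\log n/\log\log n)$ rounds with demand queries [MMS26]. This leads to the following question.

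> *Can a good approximation to the matching size be computed with a subquadratic number of queries, arranged in polylogarithmically many rounds?*

### 1.2 Our Contributions

It cannot. Throughout, logarithms are to base 2, and query bounds count all rounds together.

**Theorem 1.** *For every constant $\varepsilon\in(0,1)$ there is $c>0$ such that the following holds for all large $n$ and all $r\ge1$. Suppose a randomized $r$-round algorithm makes at most $n^{2-\varepsilon}$ degree, neighbor and pair queries, and $\alpha$-approximates $\mu(G)$ with probability at least $2/3$ on simple bipartite $n$-vertex graphs. Then*
$$\alpha\ \ge\ \frac{n^{c/\log(2r)}}{\log n}.$$
*In particular, a polylogarithmic approximation requires $n^{\Omega(1/\log\log n)}$ rounds.*

Thus the exponent of the approximation improves only with the *logarithm* of the number of rounds. Already for $r=1$, the theorem raises the $\tilde\Omega(n^{1.5})$ bound of [Sha26] for polylogarithmic approximations to $n^{2-o(1)}$. Our constant $c$ is small, so we do not recover the exponent $1/3$ of that paper.

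We match Theorem 1 with two algorithms. Both use only degree and neighbor queries and succeed with probability $1-o(1)$.

**Theorem 2.** *For every integer $1\le k\le\log n$, an $O(n^{1/k}\log^5n)$-approximation to $\mu(G)$ can be computed with $\tilde O(n)$ queries in $2^k$ rounds.*

**Theorem 3.** *A $(2+o(1))$-approximation to $\mu(G)$ can be computed with $n^{1+o(1)}$ queries in $n^{O(1/\log\log n)}$ rounds.*

**Corollary 1.1.** *Fix $\varepsilon\in(0,1/2)$ and let $c$ be as in Theorem 1. For every query budget in $[n^{1+\varepsilon},n^{2-\varepsilon}]$ and every $\alpha\in[2+\varepsilon,n^{c/3}]$, the minimum number of rounds for an $\alpha$-approximation is $2^{\Theta(\log n/(\log\alpha+\log\log n))}$.*

The lower bound is Theorem 1 rearranged. For the upper bound, use Theorem 3 if $\alpha\le\log^{12}n$, and Theorem 2 with $k=\lceil2\log n/\log\alpha\rceil$ otherwise.

All these results also hold for the minimum vertex cover size. For Theorem 1 this follows from König's theorem, and our algorithms estimate both quantities at once. Section 6 extends the lower bound to rounds of tree probes and to local computation algorithms.

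### 1.3 Technical Overview

This subsection is informal.

**Graph construction.** Vertices have hidden types $1,\dots,k+1$, and edges have hidden levels. Each level is $\beta$ times rarer than the previous one, where $\beta\approx\alpha\log n$ and $k=\Theta(\log n/\log\beta)$. The yes and no instances differ only at level $k$. Expected degrees are balanced so that a vertex of type $j$ stands out only after neighbors of type $j-1$ have been recognized.

**Rank and debt.** We analyze the observed graph by repeatedly deleting its pendant edges together with its lowest level. The number of steps that an edge survives is its *rank*. The algorithm learns nothing about the answer unless some edge reaches rank $k$.

The algorithm also knows little about the level of an edge beyond its rank. We call the gap between the two the *debt* of the edge. Exploring a path of total debt $B$ amounts to a lucky guess of probability about $\beta^{-B}$. Consequently, short paths have debt $O(k)$ at all times.

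**Raising ranks is slow.** To raise the rank of an edge, the algorithm must explore high-level edges below it. The debt limit forces it to raise their ranks before going much deeper, and the same holds recursively. A potential function turns this into a recurrence $\phi_i\ge\phi_{i-1}+\Omega(\phi_{i-O(1)})$, whose solution is exponential. Hence gaining $\Omega(k)$ in rank inside a tree takes $2^{\Omega(k)}$ rounds.

**Cycles.** With nearly quadratically many queries, the observed graph has many cycles, and these provide rank for free. Suppose only an $n^{-\rho}$ fraction of the vertices benefit from cycles at one level. We show that only about an $n^{-2\rho}$ fraction benefit at a suitably higher level. After constantly many such steps, none do.

### 1.4 Related Work

**Sources of the lower bound.** The top level of our instance is the $A$/$B$ gadget of [Sha26]. The hierarchy below it is in the spirit of the cluster trees of [KMW16] and the locally indistinguishable graphs of [KMNT20]. Dummy vertices go back to [PR07], and degree-preserving edge switches are a standard embedding device (see [ER18]).

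Azarmehr, Behnezhad, Ghafari and Sudan [ABGS25] showed that revealing walks in a cluster tree are improbable. They deduced a $\Delta^{\Omega(\log\Delta/\log\log\Delta)}$ probe bound for non-adaptive local algorithms. The strategy of reducing the influence of cycles level by level is due to [BRR24]. The main new ingredient here is the debt argument, which gives a bound exponential in the depth of the hierarchy.

**Sources of the algorithms.** Theorem 2 is a batched version of the recursive level tests of [KMNT20]. Theorem 3 combines such tests with a sampled version of the "raise or stuck" rule of [BEKS19], which builds on [BCS17].

## 2 Preliminaries

**Model and notation.** A degree query returns $\deg(v)$. A neighbor query returns the $i$-th entry of the adjacency list of $v$, or NULL. A pair query reports whether $uv$ is an edge. An $r$-round algorithm asks $r$ batches of queries, each determined by its random bits and the answers to earlier batches. We count only queries and rounds.

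An $\alpha$-approximation to $\mu$ is a number in $[\mu/\alpha,\mu]$. We write $\tau(G)$ for the minimum vertex cover size, so $\mu\le\tau\le2\mu$. For a graph $H$, $|H|$ is its number of edges. An edge is **pendant** if it has an endpoint of degree one.

**Probability bounds.** "With high probability" (w.h.p.) means with probability $1-o(1)$. We use standard Chernoff bounds, including the following form. If $X$ is a sum of independent indicators with mean $\nu$, then for $R\ge\nu$,
$$\Pr[X\ge R]\le(e\nu/R)^R.\tag{1}$$

## 3 The Lower Bound

We first construct an $N$-vertex **core** graph $G_0$ that is hard for $N^{2-\varepsilon}$ pair queries. We then embed it in a graph $G$ on which other queries give no extra power.

Fix $\varepsilon\in(0,1)$ and a sufficiently large constant $C=C(\varepsilon)$. Let $\beta$ and $r$ be positive integers satisfying
$$\beta\ge\log N,\qquad\kappa:=\frac{\log N}{\log\beta}\ge C\log(2r).\tag{2}$$
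Set
$$k=\lfloor\varepsilon\kappa/100\rfloor-4,\qquad p=\beta^{k+3}/N,\qquad S=N^{\varepsilon/100},\qquad B=12\kappa.$$
Then $\beta^{k+4}\le S$, $p\le S/N$, $k\le\kappa=o(\log N)$, and $r\le2^\kappa=N^{o(1)}$. All $o(1)$ terms below are uniform over $\beta$, $r$ and the algorithm.

### 3.1 The Hard Instance Construction

**Types.** Each $v\in[N]$ independently receives a type $\sigma_v\in[k+1]$. Each type $j\le k$ has probability $\pi_j=1/\beta$, and type $k+1$ has probability $\pi_{k+1}=1-k/\beta$. Let $m_j=\sum_{i\ge j}\pi_i$, which is $1-o(1)$ for all $j\le k+1$.

**Weights.** We define a symmetric function $w$ on pairs of types. For $1\le j\le k-1$, in both the yes and the no case,
$$w(j,j)=\beta^{-j}\bigl(1-m_{j+2}(1-1/\beta)\bigr),\qquad w(j,j+1)=0,$$
$$w(j,x)=\beta^{-j-1}(1-1/\beta)\quad\text{for }x\ge j+2.$$
The three remaining values depend on the case.

| | $w(k,k)$ | $w(k,k+1)$ | $w(k+1,k+1)$ |
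|---|---|---|---|
| yes | $\beta^{-k}$ | $0$ | $\beta^{-k-2}/m_{k+1}$ |
| no | $\beta^{-k}(1-m_{k+1})$ | $\beta^{-k-1}$ | $0$ |

**The core.** Each pair $e=uv$ of distinct vertices is **flagged** with probability $p$ and receives a uniform **threshold** $\theta_e\in[0,1]$. All types, flags and thresholds are independent. Let
$$Y_e=\mathbf 1[\theta_e<w(\sigma_u,\sigma_v)].$$
The edges of $G_0$ are the flagged pairs with $Y_e=1$. The **level** of a pair is
$$\lambda(uv)=\max\{j\in\{0,\dots,k\}:\ \sigma_u\ge j,\ \sigma_v\ge j,\ \theta_{uv}\le\beta^{-j}\}.$$

**The graph $G$.** For $i,j\in[\beta]$ and $u,v\in[N]$, create left vertices $x_u^{ij},\bar x_u^j$ and right vertices $y_v^{ij},\bar y_v^i$. The $2\beta N$ barred vertices are **dummies**. The subscript of a vertex is its **index**. For each tuple $(i,j,u,v)$, add two edges:

- if $uv\in G_0$, add $x_u^{ij}y_v^{ij}$ and $\bar x_u^j\bar y_v^i$;
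- otherwise, add $x_u^{ij}\bar y_v^i$ and $\bar x_u^jy_v^{ij}$.

Each edge determines its tuple, so $G$ is simple. A tuple gives exactly one neighbor to each of $x_u^{ij}$, $y_v^{ij}$, $\bar x_u^j$ and $\bar y_v^i$. We store these neighbors at list positions $v$, $u$, $(i-1)N+v$ and $(j-1)N+u$, respectively.

### 3.2 Properties of the Hard Instance

The following is immediate from the construction.

**Observation 3.1.** *The degrees in $G$ do not depend on $G_0$. Each neighbor or pair query to $G$ can be answered with at most one pair query to $G_0$, and that pair is determined by the query alone.*

Let $d_j(x)=\sum_{y\ge j}\pi_y\,w(x,y)$. The weights were chosen to satisfy the next claim.

**Claim 3.2.** *The following hold in both cases.*

1. *For $0\le j\le k$ and types $x,y\ge j$, we have $0\le w(x,y)\le\beta^{-j}$.*
2. *For $2\le j\le k$, the value $w(j-1,x)$ depends only on $\min(x,j+1)$, and not on the case.*
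3. *For $1\le j\le k$, we have $d_j(j)=\beta^{-j-1}$, and $d_j(x)=\beta^{-j-2}$ for all $x>j$.*

*Proof.* Parts 1 and 2 can be read off the definition, as can part 3 for $j=k$. For $j<k$ we use downward induction. First,
$$d_j(j)=w(j,j)/\beta+m_{j+2}\beta^{-j-1}(1-1/\beta)=\beta^{-j-1}.$$
Next, $d_j(j+1)=d_{j+1}(j+1)=\beta^{-j-2}$. Finally, for $x\ge j+2$,
$$d_j(x)=\beta^{-j-2}(1-1/\beta)+\beta^{-j-3}=\beta^{-j-2}.\qquad∎$$

**Claim 3.3.** *W.h.p., for every $0\le j\le k$, each vertex lies in at most $\beta^{k-j+4}$ flagged pairs of level at least $j$.*

*Proof.* The expected number of flagged pairs at a vertex with threshold at most $\beta^{-j}$ is at most $\beta^{k-j+3}$. By (1), the bound fails with probability at most $(e/\beta)^{\beta^4}$. Take a union bound over vertices and levels. ∎

**Lemma 3.4.** *W.h.p., in the yes case $\mu(G_0)\ge N/4$ and $\mu(G)\ge\beta^2N/2$. W.h.p., in the no case $\tau(G_0)\le2kN/\beta$ and $\mu(G)\le6k\beta N$.*

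*Proof.* W.h.p. at most $2kN/\beta=o(N)$ vertices have type at most $k$. In the no case they cover $G_0$. Their $2\beta^2$ copies, together with the dummies, then cover $G$.

In the yes case, vertices of type $k+1$ are adjacent independently with probability at least $\beta/N$. The probability that some $\lceil N/4\rceil$ of them span no edge is at most $2^Ne^{-\Omega(\beta N)}=o(1)$. So a maximal matching among them has at least $N/4$ edges. Each such edge gives $2\beta^2$ edges of a matching in $G$. ∎

The main work is to prove the following lemma.

**Lemma 3.5.** *Assume (2). For every deterministic $r$-round algorithm making at most $N^{2-\varepsilon}$ pair queries to $G_0$, the distributions of its answers in the two cases have total variation distance $o(1)$.*

*Proof of Theorem 1.* Suppose $\alpha\log n<n^{c/\log(2r)}$. Let $\beta=\lceil\alpha\log n\rceil$ and $N=\lfloor n/(4\beta^2)\rfloor$. Then $\log\beta\le2c\log n/\log(2r)$ and $N\ge n^{1-5c}$.

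For small enough $c$, condition (2) therefore holds with the constant $C(\varepsilon/2)$, and $n^{2-\varepsilon}\le N^{2-\varepsilon/2}$. Build $G$ with parameter $\varepsilon/2$ and pad it to $n$ vertices with isolated vertices.

By Lemma 3.4, the matching sizes in the two cases differ w.h.p. by a factor of at least $\beta/(12k)>\alpha$. So the algorithm distinguishes the cases with advantage $1/3-o(1)$, and some fixing of its random bits retains this advantage. Observation 3.1 turns it into an $r$-round algorithm making pair queries to $G_0$. This contradicts Lemma 3.5. ∎

### 3.3 Limitations of the Algorithm

Fix an algorithm as in Lemma 3.5, and assume it never repeats a query. Its **transcript** records whether each queried pair is flagged and, if so, the bit $Y_e$. This determines the true answers. The **observed graph** $H^t$ consists of all flagged pairs queried in rounds $1,\dots,t$, including those with $Y_e=0$.

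**Definition 3.6 (Peeling).** Let $H_0^t=H^t$. For $j=1,\dots,k$, stage $j$ produces
$$H_j^t=\{e\in H_{j-1}^t:\ e\text{ is not pendant in }H_{j-1}^t\text{ and }\lambda(e)\ge j\}.$$
The **rank** of $e\in H^t$ is $s_t(e)=\max\{j:e\in H_j^t\}$, so $s_t(e)\le\lambda(e)$. The edge is **hidden** at time $t$ if $s_t(e)<\lambda(e)$. Its **debt** is
$$\mathrm{debt}_t(e)=\max\{0,\ \lambda(e)-s_t(e)-3\}.$$

We will use two simple facts.

- Ranks never decrease over time, since $H_j^t\subseteq H_j^{t+1}$ by induction on $j$.
- The edges that are removed while pendant form a forest, since an edge of an intact cycle is not pendant. Every hidden edge belongs to this forest.

The next two lemmas contain everything we need about what the algorithm knows.

**Lemma 3.7.** *For every full transcript $\mathcal T$, the probability $\Pr[\mathcal T\text{ occurs and }H_k^r=\emptyset]$ is the same in the two cases.*

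**Lemma 3.8.** *In either case, the following holds w.h.p. At every time $t\le r$, every path of at most $\log N$ hidden edges has total debt less than $B$.*

*Proof of Lemmas 3.7 and 3.8.* Fix a possible transcript of the first $t$ rounds. Let $H$ be its observed graph and $y$ its vector of bits. The transcript occurs exactly when the queried pairs have the recorded flags and $Y_e=y_e$ for all $e\in H$.

The event concerning flags has the same probability in both cases and is independent of $(\sigma,\theta)$. It therefore suffices to study the event $\{Y=y\}$ on the fixed graph $H$, under the product distribution of $(\sigma,\theta)$.

*Step 1: Partitioning into boxes.* We run the peeling while exposing only part of the randomness. Before stage $j$, the following invariant holds:

- for each vertex $v$ incident to $H_{j-1}$, we know only $\min(\sigma_v,j)$, and $\sigma_v\ge j-1$;
- for each $e\in H_{j-1}$, we know only that $\theta_e\le\beta^{1-j}$.

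In stage $j$, give each pendant edge a **tip**: its endpoint of degree one, or the smaller endpoint if both have degree one. For every other vertex $v$ incident to $H_{j-1}$, expose $\min(\sigma_v,j+1)$. For every non-pendant edge, expose whether $\theta_e\le\beta^{-j}$. This determines $H_j$ and preserves the invariant.

The outcomes of this procedure partition the space of $(\sigma,\theta)$ into product sets, which we call **boxes**. The coordinates remain independent within a box. The procedure never uses $w$, so the boxes and their probabilities are the same in both cases.

*Step 2: One edge.* Fix a box and an edge $e=uv$ removed in stage $j$. We associate with $e$ a constant $c_e$ that does not depend on the case.

Suppose first that $e$ was not pendant. There are two possibilities.

- An endpoint has type $j-1$. Then $w(\sigma_u,\sigma_v)$ is determined by the box, by Claim 3.2(2).
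- Both types are at least $j$ and $\theta_e>\beta^{-j}$. Then $Y_e=0$, by Claim 3.2(1).

Either way, averaging $\mathbf 1[Y_e=y_e]$ over $\theta_e$ gives a constant $c_e$.

Suppose now that $e$ was pendant with tip $v$. Within the box, $\theta_e$ is uniform on $[0,\beta^{1-j}]$ and $\min(\sigma_u,j+1)$ is fixed. The type $\sigma_v$ either equals $j-1$ or is conditioned only on being at least $j$. Accordingly, the average of $Y_e$ over $(\sigma_v,\theta_e)$ is
$$\beta^{j-1}w(\sigma_u,j-1)\qquad\text{or}\qquad\beta^{j-1}d_j(\sigma_u)/m_j.$$
By Claim 3.2, this value is constant on the box and does not depend on the case. So averaging $\mathbf 1[Y_e=y_e]$ over $(\sigma_v,\theta_e)$ again gives a constant $c_e$.

For such a pendant edge we also have, for every value of $\sigma_u$ in the box,
$$\mathbb E_{\sigma_v,\theta_e}\bigl[\mathbf 1[Y_e=y_e]\,\beta^{\mathrm{debt}(e)/2}\bigr]\le2c_e.\tag{3}$$
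Indeed, if an endpoint has type $j-1$, the debt is zero. Otherwise the average of $Y_e$ lies in $[\beta^{-3},2\beta^{-2}]$ by Claim 3.2(3), so $c_e\ge\beta^{-3}$. A debt of $i\ge1$ requires $\theta_e\le\beta^{-j-2-i}$, which has probability $\beta^{-3-i}\le c_e\beta^{-i}$. The left side of (3) is thus at most $c_e(1+\sum_{i\ge1}\beta^{-i/2})\le2c_e$.

*Step 3: All edges.* Average $\prod_e\mathbf 1[Y_e=y_e]$ over the box, treating the edges in order of removal. When we reach a pendant edge, all other edges at its tip were removed in earlier stages. The type of the tip therefore occurs in no other remaining factor. So each removed edge contributes exactly $c_e$.

If $H_k=\emptyset$ on the box, this gives $\Pr[Y=y\mid\text{box}]=\prod_ec_e$ in both cases. Summing over these boxes proves Lemma 3.7.

For Lemma 3.8, take any box. It determines the forest of edges removed while pendant, and this forest has at most $N^2$ paths. Let $P$ be one with at most $\log N$ edges. Repeat the averaging, using (3) on the edges of $P$. The factors from $H_k$ involve no tips and are unaffected. We obtain
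$$\mathbb E\bigl[\beta^{\mathrm{debt}(P)/2}\ \big|\ \text{box},\,Y=y\bigr]\le2^{|P|}\le N.$$
Since $\beta^{B/2}=N^6$, Markov's inequality bounds the conditional probability of $\mathrm{debt}(P)\ge B$ by $N^{-5}$. A union bound over paths and rounds gives failure probability at most $rN^{-3}$. ∎

## 4 The Debt Argument

**High-level idea.** By Lemma 3.7, it remains to show that w.h.p. no edge reaches rank $k$. We fix either of the two cases and show that the number of edges of high rank drops rapidly.

**Lemma 4.1.** *Let $\gamma>0$ be a constant, and let $C$ be large enough in terms of $\varepsilon$ and $\gamma$. Let $h$ be an integer with $\gamma\kappa\le h\le k$, and put $g=\lfloor\varepsilon h/10^4\rfloor$. If w.h.p. $|H^r_{k-h}|\le M$, then w.h.p.*
$$|H^r_{k-g}|\le M^2N^{\varepsilon/10-1}.$$

*Proof of Lemma 3.5.* Each new query is flagged with probability $p$, so $\mathbb E|H^r|\le SN^{1-\varepsilon}$. Hence w.h.p.
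$$|H^r|\le N^{1-\varepsilon/2}.\tag{4}$$
Apply Lemma 4.1 repeatedly, starting from $h=k$. Each application turns a bound $N^{1-\rho}$ with $\rho\ge\varepsilon/2$ into a bound $N^{1-3\rho/2}$, and shrinks $h$ by a constant factor.

After $O(\log(2/\varepsilon))$ applications the bound is below 1. The number of applications is constant, so a single $\gamma=\gamma(\varepsilon)$ serves for all of them. Thus $H_k^r=\emptyset$ w.h.p. in both cases, and Lemma 3.7 finishes the proof. ∎

The rest of this section proves Lemma 4.1. Set
$$j=k-2g,\qquad L=\lceil24\kappa/h\rceil,\qquad\ell_0=\lceil6/\varepsilon\rceil,\qquad D=\ell_0L.$$
The numbers $L$ and $D$ are bounded in terms of $\varepsilon$ and $\gamma$. Since $\kappa\ge C$ is large, we may assume that
$$g\ge2D,\qquad g\ge\frac{\varepsilon\gamma\kappa}{2\cdot10^4},\qquad2g+4\le\frac{\varepsilon h}{2500}.$$

### 4.1 Heavy and Light Components

Let $I^t$ be the graph on $[N]$ formed by the edges of $H^t$ of level at least $j$. A component of $I^t$ is **heavy** if it contains an edge of $H^t_{k-h}$, and **light** otherwise. Isolated vertices are light components.

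Let $U^t$ be the set of vertices in heavy components. Then $\emptyset=U^0\subseteq U^1\subseteq\cdots\subseteq U^r$. Call time $t$ **good** if

- $|H^t|\le N^{1-\varepsilon/2}$ and $|U^t|\le2MS$, and
- every light component of $I^t$ is a tree with at most $S$ vertices and diameter less than $L$.

**Claim 4.2.** *W.h.p. all times are good.*

*Proof.* Assume (4), the bound $|H^r_{k-h}|\le M$, and the conclusions of Claim 3.3 and Lemma 3.8.

An edge of $I^t\setminus H^t_{k-h}$ is hidden and has debt at least $h-2g-2\ge h/2$. So these edges form a forest. They contain no path of $L$ edges, because $Lh/2\ge B$.

The maximum degree of $I^t$ is at most $\beta^{2g+4}$, and $L\le25\kappa/h$. A ball of radius $L-1$ in $I^t$ therefore has size at most
$$\beta^{(2g+4)L}\le N^{25(2g+4)/h}\le S.$$
This proves the assertion about light components. Finally, every vertex of $U^t$ is within distance $L-1$ of an endpoint of an edge of $H^t_{k-h}$. Hence $|U^t|\le2MS$. ∎

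### 4.2 Building a Forest

Consider round $t+1$, and call the edges of $H^{t+1}\setminus H^t$ **new**. A **blob** is a component of the graph obtained from $I^{t+1}$ by deleting $U^t$. It consists of light components of $I^t$ joined by new edges.

An **ear** is a sequence of distinct new edges $e_1,\dots,e_\ell$ in which $e_i$ joins $K_{i-1}$ to $K_i$. Here $K_0=K_\ell=U^t$, and $K_1,\dots,K_{\ell-1}$ are distinct light components of $I^t$. For $\ell=1$, an ear is a new edge inside $U^t$.

**Claim 4.3.** *W.h.p. every blob of every round is a tree of diameter less than $D$, and all rounds together have at most $S^8M^2/N$ ears.*

*Proof.* Condition on all types, all thresholds, and the transcript of the first $t$ rounds. This determines $I^t$, $U^t$ and the next batch of queries. The pairs in that batch are still flagged independently with probability $p$. Suppose time $t$ is good.

Index a symmetric matrix $A$ by the light components. Its diagonal is zero, and $A_{KK'}$ counts the pairs between $K$ and $K'$ queried in round $t+1$. The entries are at most $S^2$ and sum to at most $2N^{2-\varepsilon}$. So its Frobenius norm satisfies
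$$p\|A\|_F\le\sqrt2\,S^2N^{-\varepsilon/2}\le\zeta:=N^{-\varepsilon/3}.$$

Contract each light component, and consider the multigraph formed by the new edges outside $U^t$.

- It has a loop with probability at most $p\cdot2|H^t|S\le\zeta$.
- It has a cycle of length at least two with probability at most $\sum_{\ell\ge2}p^\ell\,\mathrm{tr}(A^\ell)\le\sum_{\ell\ge2}\zeta^\ell\le\zeta$.
- It has a path of $\ell_0$ edges with probability at most $p^{\ell_0}\mathbf 1^{\top}A^{\ell_0}\mathbf 1\le N\zeta^{\ell_0}\le1/N$.

If none of these occurs, each blob is a tree of diameter at most $\ell_0(L-1)+\ell_0-1<D$.

To count ears, let $z_K$ be the number of vertex pairs between $U^t$ and $K$. Then $\|z\|^2\le N|U^t|^2S^2$. The expected number of ears is at most
$$p|U^t|^2+\sum_{\ell\ge2}p^\ell z^{\top}A^{\ell-2}z\ \le\ p|U^t|^2+2p^2\|z\|^2\ \le\ \frac{12S^6M^2}{N}.$$

Sum these bounds over the rounds that start at a good time. Since $r=N^{o(1)}$, the claim follows from Markov's inequality and Claim 4.2. ∎

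From now on, fix an outcome satisfying Lemma 3.8 and Claim 4.3. The rest of the argument is deterministic.

We grow a rooted forest $F^t$ on $U^t$. The set $U^{t+1}\setminus U^t$ is a union of blobs, and it includes every blob adjacent to $U^t$ in $I^{t+1}$. Add each of these blobs to the forest as follows.

- If the blob has edges of $I^{t+1}$ to $U^t$, choose one and hang the blob from it.
- Otherwise, make the blob a new tree with an arbitrary root.

The remaining new edges of $I^{t+1}[U^{t+1}]$ are called **surplus**. Each either lies inside $U^t$ or is an additional edge from $U^t$ to a blob. So each is the first edge of an ear, and there are at most $S^8M^2/N$ surplus edges in total.

Let $b(u)$ be the time at which $u$ joins the forest. If $u$ is not a root, let $e_u$ be the edge to its parent; this edge never changes. At time $b(u)$ the subtree of $u$ lies in one blob, so it has height less than $D$. The final forest has depth at most $rD$.

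Call a non-root vertex **clean** if no vertex of its subtree in $F^r$, itself included, is an endpoint of a surplus edge. Children of clean vertices are clean.

**Claim 4.4.** *Let $u$ be clean, let $t\ge b(u)$, and let $i\ge1$. If $s_t(e_u)\ge j+i$, then $u$ has a child $v$ in $F^t$ with $s_t(e_v)\ge j+i-1$. Consequently, $s_{b(u)}(e_u)<j+D$.*

*Proof.* The edge $e_u$ is not pendant in $H^t_{j+i-1}\subseteq I^t$, so $u$ has another edge in that graph. That edge is not surplus, so it leads to a child. Iterating gives a downward path of $i$ edges from $u$. At time $b(u)$, this forces $i<D$. ∎

### 4.3 Raising Ranks Takes Exponentially Many Rounds

**Lemma 4.5.** *Every clean vertex $u$ has $s_r(e_u)<j+g$.*

*Proof.* Say that a clean vertex $u$ **reaches** $i$ if $s_r(e_u)\ge j+i$. Suppose that some clean vertex reaches $g$. Put
$$a=\lceil24B/g\rceil,\qquad\xi=(1+1/a)^{1/(a-2)}.$$
Then $24\le a\le25B/g$ and $\log\xi\le3/a^2$.

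For $0\le i\le g$ and a vertex $u$ that reaches $i$, define its waiting period
$$T(u,i)=\{t:\ b(u)\le t\le r,\ s_t(e_u)<j+i\}.$$
Let $W_t(u,i)$ be the largest total debt, at time $t$, of a downward path from $u$ in $F^t$ consisting of at most $i$ hidden edges. The empty path is allowed. Define
$$\Phi(u,i)=\sum_{t\in T(u,i)}\xi^{W_t(u,i)},\qquad\phi_i=\min_{u\text{ reaches }i}\Phi(u,i).$$
The sequence $\phi_i$ is nondecreasing. Claim 4.4 gives $\phi_D\ge1$, and Lemma 3.8 gives
$$\phi_g\le r\,\xi^B\le r\cdot2^{3B/a^2}\le r\cdot2^{g/(8a)}.\tag{5}$$

We now prove that, for $a+1\le i\le g$,
$$\phi_i\ge\phi_{i-1}+\frac1a\,\phi_{i-1-a}.\tag{6}$$
Let $u$ reach $i$. Apply Claim 4.4 at the first time $t\ge b(u)$ with $s_t(e_u)\ge j+i$. It gives a child $v$ that reaches $i-1$ and satisfies
$$T(v,i-1)\subseteq T(u,i)\qquad\text{and}\qquad\lambda(e_v)\ge j+i-1.$$
At every time $t\in T(v,i-1)$ the edge $e_v$ is hidden, so
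$$W_t(u,i)\ge\mathrm{debt}_t(e_v)+W_t(v,i-1).$$
During the shorter period $T(v,i-1-a)$ we have $s_t(e_v)\le j+i-2-a$, and hence $\mathrm{debt}_t(e_v)\ge a-2$. Therefore
$$\Phi(u,i)\ \ge\ \Phi(v,i-1)+(\xi^{a-2}-1)\sum_{t\in T(v,i-1-a)}\xi^{W_t(v,i-1)}\ \ge\ \Phi(v,i-1)+\frac{\Phi(v,i-1-a)}{a}.$$
This proves (6).

Summing (6) over the indices $i+a+1,\dots,i+2a$ gives $\phi_{i+2a}\ge\phi_{i+a}+\phi_i\ge2\phi_i$. Since $\phi_D\ge1$ and $g\ge2D$, it follows that $\phi_g\ge2^{g/(4a)-1}$. Comparing with (5),
$$\log(2r)\ \ge\ \frac g{8a}\ \ge\ \frac{g^2}{200B}\ \ge\ \Bigl(\frac{\varepsilon\gamma}{2\cdot10^4}\Bigr)^2\frac{\kappa}{2400}.$$
For large $C$ this contradicts (2). ∎

*Proof of Lemma 4.1.* Every edge of $H^r_{k-g}=H^r_{j+g}$ lies in a heavy component of $I^r$. By Lemma 4.5, it is either surplus or the parent edge of a vertex that is not clean. Each surplus edge prevents at most $2(rD+1)$ vertices from being clean. Hence
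$$|H^r_{k-g}|\le(2rD+3)\,S^8M^2/N\le S^{10}M^2/N=M^2N^{\varepsilon/10-1}.\qquad∎$$

## 5 The Algorithms

In this section $G$ is an arbitrary $n$-vertex graph, and the parameters of Sections 3 and 4 are no longer in use. Both algorithms read all degrees in their first round, so we may assume $\mu=\mu(G)\ge1$.

**From covers to estimates.** For each power of two $\Delta\in[2,2n]$, we will define a random vertex cover $C_\Delta$ that contains all vertices of degree above $\Delta$. Let $\Delta^*$ be the power of two in $[2\mu,4\mu)$.

**Lemma 5.1.** *Let $f\ge1$. Suppose that, given the degrees, membership in the covers $C_\Delta$ can w.h.p. be decided for any collection of vertices in $R$ rounds, with $f\Delta$ queries per vertex. Then $R+1$ rounds and $\tilde O(nf)$ queries suffice to compute a number $z$ such that, w.h.p.,*
$$\tau(G)\le z\le(1+o(1))|C_{\Delta^*}|.$$

*Proof.* For all $\Delta$ in parallel, test $\lceil n\log^4n/\Delta\rceil$ uniformly random vertices. By the Chernoff bound, w.h.p. each resulting estimate $\hat c_\Delta$ is within $(|C_\Delta|+\Delta)/\log n$ of $|C_\Delta|$. Let
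$$z=\min_\Delta\frac{\hat c_\Delta+\Delta/\log n}{1-1/\log n}.$$
Each term is at least $|C_\Delta|\ge\tau(G)$. The term for $\Delta^*$ gives the upper bound, because $\Delta^*\le4|C_{\Delta^*}|$. ∎

If $|C_{\Delta^*}|\le\alpha\mu$, then rescaling $z$ gives a $(1+o(1))\alpha$-approximation to both $\mu$ and $\tau$. Aborting when the query budget is exceeded makes the query bounds hold in the worst case.

### 5.1 Large Approximation Factors

Let $p_j=\Delta^{j/k-1}$ for $0\le j\le k$. For each vertex $v$ and each $j\in[k]$, form $N_j(v)$ by selecting each position of the list of $v$ independently with probability $p_j$.

> **Algorithm 1 (definition of $C_\Delta$).**
> 1. Let $V_1$ be the set of vertices of degree at most $\Delta$.
> 2. For $j=1,\dots,k$, obtain $V_{j+1}$ from $V_j$ by removing each $v$ for which
> $$|N_j(v)\cap V_i|>\frac{p_j}{2kp_i}\quad\text{for some }i\le j.$$
> 3. Set $C_\Delta=V\setminus V_{k+1}$.

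*Proof of Theorem 2.* Taking $i=j$ shows that every $v\in V_{j+1}$ has $N_j(v)\cap V_j=\emptyset$. Since $p_k=1$, the set $C_\Delta$ is a vertex cover.

*Rounds and queries.* For $v\in V_j$, the procedure $\mathrm{Test}_j(v)$ decides whether $v\in V_{j+1}$. It reads $N_j(v)$ in one round and then performs steps $i=1,\dots,j$.

At step $i$ it knows $N_j(v)\cap V_i$. If this set exceeds its threshold, it reports that $v$ is removed. Otherwise, if $i<j$, it runs $\mathrm{Test}_i$ on all members of the set in parallel.

The round counts satisfy $R_j\le1+\sum_{i<j}R_i$, so $R_j\le2^{j-1}$. By (1), w.h.p. $|N_j(v)|\le10p_j\Delta\log n$ for all $\Delta$, all $j$ and all $v\in V_1$. The query counts then satisfy
$$Q_j\le10p_j\Delta\log n+\sum_{i<j}\frac{p_j}{2kp_i}Q_i.$$
By induction, $Q_j\le20p_j\Delta\log n$. Running the $k$ tests in order decides membership in $2^k-1$ rounds with $\tilde O(\Delta)$ queries.

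*Size.* Let $\Delta=\Delta^*$. A vertex of degree above $2\mu$ is covered by every maximal matching, so $|V\setminus V_1|\le2\mu$.

The samples $N_j(v)$ are independent of $V_1,\dots,V_j$. A vertex with more than $5\ln n/p_j$ neighbors in $V_j$ thus stays in $V_{j+1}$ with probability at most $n^{-5}$. So, except with probability $n^{-3}$, each $G[V_i]$ has maximum degree at most $5\ln n/p_{i-1}$. This also holds for $i=1$, since $p_0=1/\Delta$. Using $\tau\le2\mu$, we get
$$\mathbb E\bigl[p_i\,|G[V_i]|\bigr]=O(\mu\,n^{1/k}\log n).$$

Given $V_1,\dots,V_j$, Markov's inequality shows that $v\in V_j$ is removed at step $j$ with probability at most $\sum_{i\le j}2kp_i|N(v)\cap V_i|$, where $N(v)$ is its neighborhood. Summing over $v$ and $j$ gives
$$\mathbb E|C_\Delta|=O(k^3\mu\,n^{1/k}\log n).$$
Hence w.h.p. $|C_\Delta|=O(\mu\,n^{1/k}\log^5n)$. Lemma 5.1 completes the proof. ∎

### 5.2 A $(2+o(1))$-Approximation

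Set
$$b=\lceil\sqrt{\log n}\rceil,\quad s=\lceil4\ln\ln n\rceil,\quad\eta=\frac1{s^2b},\quad K=s^3b,\quad k=\lceil\log_b\Delta\rceil,\quad T=k+2K.$$
Then $T=O(\log n/\log\log n)$ and $b^T\le\Delta n^{o(1)}$. Each edge $e$ has independent uniform values $\rho_1(e),\dots,\rho_T(e)\in[0,1]$.

> **Algorithm 2 (definition of $C_\Delta$).** Initially the vertices of degree at most $\Delta$ are *active*. An edge is active while both endpoints are. Each active edge starts with bid $q_1(e)=b^{-k}$. In stage $t=1,\dots,T$:
> 1. An active edge *rings* if $\rho_t(e)\le q_t(e)$, and *fires* if $\rho_t(e)\le\eta q_t(e)$. A vertex is *stuck* if one of its edges rings.
> 2. Set $q_{t+1}(e)=b\,q_t(e)$ if neither endpoint of $e$ is stuck, and $q_{t+1}(e)=q_t(e)$ otherwise.
> 3. Deactivate each active vertex $v$ for which (a) one of its edges fired, or (b) it has now been stuck $K$ times, or (c) $|E_{i,t}(v)|>6sb^{t-i}$ for some $i<t$.
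>
> Let $C_\Delta$ be the set of vertices that are inactive at the end.

The sets in rule (c) are defined as follows. Let $a_{i,t}(v)$ count the stages among $i,\dots,t-1$ in which $v$ was not stuck. Then
$$E_{i,t}(v)=\{e\ni v:\ e\text{ is active in stage }i\text{ and }\rho_t(e)\le q_i(e)\,b^{a_{i,t}(v)}\}.$$
By step 2, $E_{i+1,t}(v)\subseteq E_{i,t}(v)$. The last set, $E_{t,t}(v)$, consists of the edges at $v$ that ring in stage $t$.

An edge with bid 1 always rings, so a bid is raised at most $k$ times. An edge that is still active at the end would have been raised at least $T-2(K-1)>k$ times. Hence $C_\Delta$ is a vertex cover.

**Claim 5.2.** *W.h.p., membership in $C_\Delta$ can be decided in $2^T$ rounds with $\Delta n^{o(1)}$ queries per vertex.*

*Proof.* We first explain how to list, in one round, the edges at $v$ with $\rho_t(e)\le b^{t-1-k}$. The values are generated on demand, as in [ORRR12, Beh21].

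When this list is first needed, draw a tentative uniform value for each position of the adjacency list of $v$. Query the positions whose value is at most $b^{t-1-k}$. Define $\rho_t(uv)$ to be the tentative value from whichever endpoint needed its stage-$t$ list first, breaking ties by name. The other tentative value is ignored.

The resulting values are independent and uniform. Every edge with a small value is found by the queries of its first endpoint. By (1), w.h.p. each listing costs at most $10b^t\log n$ queries.

Now let $v$ be active in stage $t$, with its earlier stages known. The procedure $\mathrm{Stage}_t(v)$ determines whether $v$ is deactivated in stage $t$ and, if not, whether it is stuck. It obtains $E_{1,t}(v)$ from the listing and performs steps $i=1,\dots,t-1$.

At step $i$, it stops if $E_{i,t}(v)$ triggers rule (c). Otherwise it runs $\mathrm{Stage}_i$ in parallel at the other endpoints of these edges, which determines $E_{i+1,t}(v)$. At the end it knows the ringing edges and their values.

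As before, this takes at most $2^{t-1}$ rounds. The query counts satisfy
$$Q_t\le10b^t\log n+\sum_{i<t}6sb^{t-i}Q_i,$$
so $Q_t\le10b^t(1+6s)^{t-1}\log n\le\Delta n^{o(1)}$. Run the $T$ stages in order. ∎

**Claim 5.3.** *W.h.p. $|C_{\Delta^*}|\le(2+o(1))\mu$.*

*Proof.* Let $y_t(v)$ be the sum of the bids of the active edges at $v$ in stage $t$, and let $\Lambda=\mathbb E\sum_{t,v}y_t(v)$. Let $X$ count the fired edges, so that $\mathbb EX=\eta\Lambda/2$. Let $Z$ count the pairs of fired edges that share a vertex. Two such edges must fire in the same stage.

*Fired edges.* We have $y_1(v)\le1$. Also, $y_{i+1}(v)\le y_i(v)$ if $v$ is stuck in stage $i$, and $y_{i+1}(v)\le b\,y_i(v)$ otherwise.

Say that $v$ **overflows** in stage $i$ if $y_i(v)>s$ but $v$ is not stuck. Given the past, this has probability at most $e^{-y_i(v)}\mathbf 1[y_i(v)>s]$.

Suppose $y_t(v)>sb$, and let $i$ be the last stage before $t$ in which $v$ was not stuck. Then $y_t(v)\le b\,y_i(v)$, so $v$ overflowed in stage $i$. Hence
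$$y_t(v)^2\le sb\,y_t(v)+b^2\sum_{i<t}y_i(v)^2\,\mathbf 1[v\text{ overflows in stage }i].$$
Since $ye^{-y}\le se^{-s}$ for $y\ge s$, we get
$$\mathbb E\sum_{t,v}y_t(v)^2\le(sb+Tb^2se^{-s})\Lambda\le2sb\Lambda.$$
Therefore $\mathbb EZ\le\eta^2sb\Lambda=2\,\mathbb EX/s$.

The fired edges contain a matching of size at least $X-Z$, so $X-Z\le\mu$. It follows that
$$\mathbb EX\le2\mu,\qquad\mathbb EZ=o(\mu),\qquad\Lambda\le4\mu/\eta.$$

Let $h$ be the number of vertices of degree above $\Delta^*\ge2\mu$. Under any matching, each of them has an unmatched neighbor. So the matching of fired edges can be extended greedily to cover all of them, which gives $h+2(X-Z)\le2\mu$. These vertices and rule (a) together thus contribute at most $h+2X\le2\mu+2Z$ vertices to the cover.

*Rule (b).* A vertex $v$ is ever stuck with probability at most $\mathbb E\sum_ty_t(v)$. Each time it is stuck, one of its edges fires with conditional probability at least $\eta$. The expected number of vertices deactivated by (b) but not by (a) is therefore at most $(1-\eta)^K\Lambda\le e^{-s}\Lambda$.

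*Rule (c).* The expected number of vertices that ever overflow is at most $e^{-s}\Lambda$. Condition on the stages before $t$, and consider an active vertex $v$ that has not overflowed.

For each $i<t$, either $y_i(v)\le s$, or $v$ was stuck in stage $i$ and $y_i(v)\le sb$. In both situations, $|E_{i,t}(v)|$ is a sum of independent indicators with mean
$$\nu\le y_i(v)\,b^{a_{i,t}(v)}\le sb^{t-i}.$$
By (1) with $R=6sb^{t-i}$, this set triggers rule (c) with probability at most
$$(e\nu/R)\,2^{1-R}\le y_i(v)e^{-s}.$$
Summing over $i$, $t$ and $v$ gives at most $Te^{-s}\Lambda$.

In total, $|C_{\Delta^*}|$ is at most $2\mu$ plus a nonnegative random variable whose expectation is at most
$$2\,\mathbb EZ+(T+2)e^{-s}\Lambda=o(\mu).$$
Markov's inequality finishes the proof. ∎

*Proof of Theorem 3.* Combine Claims 5.2 and 5.3 with Lemma 5.1. ∎

## 6 Tree Probes and Local Computation Algorithms

A **tree probe** [ABGS25, Sha26] consists of a root vertex and a fixed sequence of instructions. Each instruction asks for a given position in the list of the root, or of the vertex returned by a given earlier instruction. A single tree probe can follow arbitrarily long walks.

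**Corollary 6.1.** *Theorem 1 remains true if each round may contain any number of tree probes, with every instruction counted as one query.*

*Proof.* In the graph $G$ of Section 3.1, consider position $i$ in the list of a vertex of index $u$. If this position exists, it holds a vertex of index $v\equiv i\pmod N$. Which such vertex it holds depends only on whether $uv\in G_0$.

So all pairs that a tree probe could need are determined by its root and its instructions. One round of tree probes is therefore simulated by one round of pair queries to $G_0$, and the proof of Theorem 1 applies. ∎

A **local computation algorithm** (LCA) receives a vertex and makes degree and neighbor probes. It reports whether the vertex belongs to a vertex cover, or is matched in a matching. The solution is determined by the graph and shared random bits, and must meet the approximation guarantee with probability at least $2/3$. On graphs of maximum degree $\Delta$, constant approximations are possible with $\mathrm{poly}(\Delta,\log N)$ probes [YYI09, KMNT20].

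**Corollary 6.2.** *Fix $a\ge1$. Suppose an LCA computes a $(\log N)^a$-approximate matching or vertex cover on $N$-vertex graphs of maximum degree at most $\Delta$, using $(\Delta\log N)^a$ probes. Then, for a suitable $\Delta=N^{\Theta(1)}$, it needs $\Delta^{\Omega(1/\log\log\Delta)}$ rounds.*

*Proof.* Take the core $G_0$ with $\varepsilon=1/(2a)$ and $\beta=\lceil\log^{a+1}N\rceil$. By Claim 3.3, its maximum degree is w.h.p. at most $\Delta=\lceil N^{\varepsilon/100}\rceil$.

Run the LCA on $\beta$ random vertices in parallel. Answer each probe by querying all pairs at the probed vertex. This uses at most $\beta N(\Delta\log N)^a\le N^{2-\varepsilon}$ pair queries and no additional rounds.

Assume the LCA succeeds, and apply Lemma 3.4. For vertex cover, the fraction of vertices in the solution is at least $1/4$ in the yes case and $o(1)$ in the no case. For matching, the two fractions are at least $1/(2\log^aN)$ and $o(1/\log^aN)$.

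The samples therefore distinguish the cases with advantage $1/3-o(1)$. By Lemma 3.5, condition (2) must fail. Hence $r\ge2^{\kappa/C-1}=\Delta^{\Omega(1/\log\log\Delta)}$. ∎

## 7 Open Problems

1. **The constant in the exponent.** With $\tilde O(n)$ queries and a large constant number $r$ of rounds, the best approximation is $n^{\Theta(1/\log r)}$. What is the leading constant, and how does it change as the budget approaches $n^2$?

2. **Approximations below two.** Subquadratic algorithms can beat the factor 2 [BRR23, BKS23]. Can they do so in $n^{o(1)}$ rounds?

3. **Optimal queries and rounds together.** Can the $n^{1+o(1)}$ queries of Theorem 3 be reduced to $\tilde O(n)$ while keeping $n^{O(1/\log\log n)}$ rounds?
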